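\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\vare}{\varepsilon}
\newenvironment{pf}{\noindent{\sc Proof:}}{\qed\smallskip}

\title[Continuous cohomology of homeomorphism groups]{The continuous (bounded) cohomology\\ of homeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
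\subjclass[2020]{57S05 (22E41, 20J06, 55R40)}
\keywords{Homeomorphism groups, continuous cohomology, bounded cohomology, van Est theorem, automatic continuity}

\begin{document}

\begin{abstract}
Let $M$ be a compact topological manifold, and let $G$ be its group of homeomorphisms, with the compact--open topology. We prove that the continuous real cohomology of $G$ is isomorphic to the cohomology of the underlying abstract group, and to that of the classifying space $BG$. This is a van Est theorem for homeomorphism groups. We also prove that the continuous bounded cohomology of $G$ coincides with its bounded cohomology, which extends the automatic continuity of homogeneous quasimorphisms to all degrees.

Both results follow from the fact, proved here, that the germs of families of homeomorphisms converging to the identity form an acyclic group.
\end{abstract}

\maketitle

\section{Preliminaries and statements}

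Let $G$ be a Hausdorff topological group, and let $G^\delta$ be the same group with the discrete topology. The space $C^p(G^\delta)$ of real $p$--cochains consists of all the functions $G^p\to\R$, and the differential is the alternating sum of the pull-backs under the face maps $G^{p+1}\to G^p$ of the bar construction. The continuous, the bounded and the bounded continuous functions form subcomplexes $C_c^\ast(G)$, $C_b^\ast(G^\delta)$ and $C^\ast_{b,c}(G)$. The inclusions induce homomorphisms of graded algebras
$$
i^\ast\colon H_c^\ast(G)\to H^\ast(G^\delta),\qquad i_b^\ast\colon H^\ast_{b,c}(G)\to H_b^\ast(G^\delta).
$$
A third homomorphism
$$
\eta^\ast\colon H^\ast(BG;\R)\to H^\ast(G^\delta)
$$
is induced by the map of classifying spaces $BG^\delta\to BG$.

Our manifolds are topological and metrizable, and may have boundary. If $N$ is a manifold, then $\Homeo(N)$ is a topological group for the compact--open topology~\cite{Arens}, and $\Homeo_\partial(N)$ denotes the subgroup that fixes $\partial N$ pointwise.

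\subsection{Continuous vs.~discrete cohomology}
The continuous cohomology of a connected Lie group is computed from its Lie algebra by van Est's theorem (see~\cite{Stasheff} for a survey). The problem of computing it for transformation groups of manifolds goes back to Bott and Haefliger. For instance, $H_c^\ast(\Diff_+(S^1))$ is generated by the Euler class and the Godbillon--Vey class~\cite{Haefliger}. For an arbitrary closed smooth manifold $M$, Nariman~\cite{Nar26} has recently proved the description of $H_c^\ast(\Diff(M))$ proposed in~\cite{Bott}. These results rest on the Gelfand--Fuks cohomology of the Lie algebra of vector fields, which has no counterpart for homeomorphisms.

Less is known about $G=\Homeo(M)$. Thurston~\cite{Thurston} proved, via foliation theory and a theorem of Mather~\cite{Mather}, that $BG^\delta\to BG$ is a homology isomorphism (see~\cite{McDuff} for a complete proof, and~\cite{Nar20} for a proof without foliations in dimension at most three). The map $\eta^\ast$ factors through $H_c^\ast(G)$, as one sees by including the constant sheaf on the nerve of $G$ in the sheaf of continuous functions. Thurston's theorem therefore implies that $i^\ast$ is surjective. A comparison of this kind for locally contractible metrizable groups, and its consequences for homeomorphism groups, are discussed in~\cite[Section 8]{Nar26}.

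To compute $H_c^\ast(G)$ one has to decide whether $i^\ast$ is injective, \emph{i.e.}~whether a continuous cocycle that admits a primitive also admits a continuous one. As far as we know, this was open even for the circle. We answer the question for every compact manifold.

\begin{teo}\label{main:teo}
Let $M$ be a compact manifold, and let $G$ be an open subgroup of $\Homeo(M)$ or of $\Homeo_\partial(M)$. Then $i^\ast$ and $\eta^\ast$ are isomorphisms. In particular, there is an isomorphism of graded algebras
$$
H_c^\ast(G)\cong H^\ast(BG;\R).
$$
\end{teo}

The dimension of $M$ is arbitrary, and $M$ need not be smoothable or triangulable. The open subgroups include the identity component $\Homeo_0(M)$ and, if $M$ is oriented, the orientation--preserving subgroup $\Homeo_+(M)$. Thurston's theorem is not used in the proof.

\begin{cor}\label{ex:cor}
Let $\Sigma$ be a closed oriented surface of genus at least two, with mapping class group ${\rm Mod}(\Sigma)$, and let $e$ and $p_1$ denote the Euler class and the first Pontryagin class. Then
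$$
\begin{array}{ll}
H_c^\ast(\Homeo_+(S^1))\cong\R[e],\qquad & H_c^\ast(\Homeo_+(S^2))\cong\R[p_1],\\[2pt]
H_c^\ast(\Homeo_+(\Sigma))\cong H^\ast({\rm Mod}(\Sigma);\R). &
\end{array}
$$
The groups $\Homeo_0(\Sigma)$ and $\Homeo_\partial(D^m)$ have no continuous cohomology in positive degree.
\end{cor}

\subsection{The case of bounded cochains}
Theorem~\ref{main:teo} may be read as an automatic continuity statement. Homomorphisms from $\Homeo(M)$ to separable groups are continuous, by work of Rosendal and Solecki~\cite{RS}, Rosendal~\cite{Rosendal} and Mann~\cite{Mann}. In degree two, bounded cohomology is closely related to quasimorphisms. Bowden, Hensel and Webb~\cite{BHW} showed that $\Homeo_0(\Sigma)$ has an infinite-dimensional space of homogeneous quasimorphisms. A step in their proof, which they attribute to Kotschick (see also~\cite{EPP}), is that homogeneous quasimorphisms on surface diffeomorphism groups are $C^0$--continuous. That argument uses homogenization to select a preferred representative, which is special to degree two. The following result holds in every degree.

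\begin{teo}\label{bounded:teo}
Let $G$ be as in Theorem~\ref{main:teo}. Then $i_b^\ast\colon H^\ast_{b,c}(G)\to H_b^\ast(G^\delta)$ is an isomorphism.
\end{teo}

For example, the computation of Monod and Nariman~\cite{MN} now shows that $H^\ast_{b,c}(\Homeo_+(S^1))$ is the polynomial algebra on the bounded Euler class.

\subsection{Infinitesimal acyclicity}\label{inf:subsec}
Both theorems are consequences of a property of the germ of $G$ at the identity. The homology of abstract groups will always have integral coefficients. A group $\Gamma$ is \emph{$n$--acyclic} if $H_k(\Gamma)=0$ for $1\leq k\leq n$, and \emph{acyclic} if this holds for every $n$.

A \emph{parameter space} is a triple $Z=(Z,Z_0,\calF)$, where $Z$ is a topological space, $Z_0\subseteq Z$ is any subset, and $\calF$ is a non-empty family of (possibly empty) open subsets of $Z$ which is closed under finite intersections. A property of points of $Z$ holds \emph{eventually} if it holds on some member of $\calF$. Consider the continuous maps $f\colon U\to G$, $U\in\calF$, such that
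\begin{itemize}
\item $f=1$ on $U\cap Z_0$;
\item $f$ tends to $1$, \emph{i.e.}~for every neighbourhood $P$ of $1$ we eventually have $f(z)\in P$.
\end{itemize}
We identify two such maps if they eventually agree. The resulting germs form an abstract group under pointwise multiplication, which we denote by $G\langle Z\rangle$. In the main example $\calF$ is the family of the open neighbourhoods of $Z_0$, and $G\langle Z\rangle$ is the group of germs along $Z_0$ of continuous maps $(Z,Z_0)\to(G,1)$.

\begin{defn}
The topological group $G$ is \emph{infinitesimally acyclic} if $G\langle Z\rangle$ is acyclic for every parameter space $Z$.
\end{defn}

\begin{teo}\label{acyclic:teo}
If $M$ is a compact manifold, then $\Homeo(M)$ and $\Homeo_\partial(M)$ are infinitesimally acyclic.
\end{teo}

We call a space \emph{locally contractible} if every neighbourhood $P$ of any point contains a neighbourhood of that point which can be contracted within $P$.

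\begin{teo}\label{comparison:teo}
Let $G$ be a metrizable infinitesimally acyclic group. Then $i^\ast$ and $i_b^\ast$ are isomorphisms. If $G$ is also locally contractible, then $\eta^\ast$ is an isomorphism.
\end{teo}

The proofs use several known ideas. The geometric input for Theorem~\ref{acyclic:teo} is the deformation theorem of Edwards and Kirby~\cite{EK}, together with Mather's infinite repetition~\cite{Mather}. In degree one, this combination is the classical proof that $\Homeo_0(M)$ is perfect, and Rybicki~\cite{Rybicki} showed that it can be carried out continuously near the identity. The use of germs of continuous maps to produce universal chain homotopies is due to Suslin~\cite{Suslin}, who applied it to general linear groups with finite coefficients.

What makes all degrees accessible is that the germs supported in an open set form a \emph{normal} subgroup. In the lowest degree in which homology might survive, every class is then a sum of classes supported in disjoint unions of small balls. We let the balls shrink with the parameter, so that the homeomorphisms in Mather's construction also tend to the identity.

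\subsection{Plan of the paper}
Section~\ref{basic:sec} contains two algebraic lemmas and the fragmentation properties that we need. Theorem~\ref{acyclic:teo} is proved in Section~\ref{acyclic:sec}. Section~\ref{comparison:sec}, which is independent of the previous two, gives the proof of Theorem~\ref{comparison:teo}. The remaining statements are deduced in Section~\ref{final:sec}. An explicit change of coordinates used in Section~\ref{acyclic:sec} is constructed in Appendix~\ref{scale:app}.

\section{Basic properties of germs of homeomorphisms}\label{basic:sec}

\subsection{Two algebraic lemmas}
In this subsection we fix an integer $n\geq 1$.

\begin{lemma}\label{cover:lemma}
Let $O_1,\ldots,O_r$ be an open cover of a space $X$. Suppose that to every open $O\subseteq X$ is assigned a normal subgroup $\Gamma(O)$ of a group $\Gamma(X)$, in such a way that:
\begin{enumerate}
\item $\Gamma(O\cap O')=\Gamma(O)\cap\Gamma(O')$ for all open $O,O'$;
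\item $\Gamma(O_j\cup O')=\Gamma(O_j)\,\Gamma(O')$ for all $j$ and all open $O'$;
\item $\Gamma(O)$ is $(n-1)$--acyclic whenever $O$ is contained in some $O_j$.
\end{enumerate}
Then $H_n(\Gamma(X))$ is generated by the images of the groups $H_n(\Gamma(O_j))$.
\end{lemma}
\begin{pf}
If $A$ is an $(n-1)$--acyclic normal subgroup of a group $\Gamma$, then the rows $1,\ldots,n-1$ of the Lyndon--Hochschild--Serre spectral sequence vanish, and we get an exact sequence
\begin{equation}\label{lhs:eq}
H_n(A)\longrightarrow H_n(\Gamma)\longrightarrow H_n(\Gamma/A)\longrightarrow 0 .
\end{equation}
For $j\geq 2$, set $A=\Gamma(O_j)$ and $B=\Gamma(O_1\cup\ldots\cup O_{j-1})$. Then $AB=\Gamma(O_1\cup\ldots\cup O_j)$, and both $A$ and $A\cap B$ are $(n-1)$--acyclic. By~\eqref{lhs:eq} for $A\cap B\subseteq B$, the group $H_n(B)$ surjects onto $H_n(B/(A\cap B))=H_n(AB/A)$. By~\eqref{lhs:eq} for $A\subseteq AB$, the map $H_n(A)\oplus H_n(B)\to H_n(AB)$ is then surjective. We conclude by induction on $j$.
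\end{pf}

The second lemma is the algebraic part of Mather's argument~\cite{Mather}.

\begin{lemma}\label{mather:lemma}
Let $A$ be an $(n-1)$--acyclic subgroup of a group $E$, and let $\Phi\colon A\to E$ be a homomorphism whose image commutes with $A$. Suppose that on every finitely generated subgroup of $A$ the homomorphisms $\Phi$ and $a\mapsto a\,\Phi(a)$ are conjugate by an element of $E$. Then the inclusion $\iota\colon A\to E$ induces the zero map on $H_n$.
\end{lemma}
\begin{pf}
The homomorphism $\Psi(a)=a\,\Phi(a)$ is the composition of the diagonal $A\to A\times A$ with the homomorphism $(a,a')\mapsto a\,\Phi(a')$. By the K\"unneth formula $H_n(A\times A)=H_n(A)\oplus H_n(A)$, so $\Psi_\ast=\iota_\ast+\Phi_\ast$ on $H_n(A)$. On the other hand, every homology class comes from a finitely generated subgroup, and inner automorphisms act trivially on homology. Hence $\Psi_\ast=\Phi_\ast$.
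\end{pf}

\subsection{Fragmentation}
Let $N$ be a manifold. Recall that a map $Z\to\Homeo(N)$ is continuous if and only if the associated map $Z\times N\to N$ is. A homeomorphism is \emph{supported in} a set $S$ if it is the identity outside $S$. We write $\Homeo_\partial^S(N)$ for the group of the elements of $\Homeo_\partial(N)$ supported in $S$.

An embedding $h\colon W\to N$ of an open subset is \emph{proper} if $h^{-1}(\partial N)=W\cap\partial N$. Let $I(W;N)$ be the space of proper embeddings, with the compact--open topology.

\begin{teo}[{\cite[Theorem 5.1]{EK}}]\label{EK:teo}
Let $W\subseteq N$ be open, let $C\subseteq W$ be compact, and let $D\subseteq N$ be a closed set with a given neighbourhood $D'$. There exist a compact set $C'\subseteq W$, a neighbourhood $Q$ of the inclusion in $I(W;N)$, and a homotopy $\varphi_t\colon Q\to I(W;N)$, $t\in[0,1]$, such that for all $h\in Q$ and all $t$:
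\begin{enumerate}
\item $\varphi_0(h)=h$, and $\varphi_1(h)$ is the identity on $C$;
\item $\varphi_t(h)=h$ on $W\setminus C'$;
\item if $h$ is the inclusion, then so is $\varphi_t(h)$;
\item if $h$ is the identity on $W\cap(D'\cup\partial N)$, then $\varphi_t(h)$ is the identity on $W\cap(D\cup\partial N)$.
\end{enumerate}
\end{teo}

By~(2) and invariance of domain, the image of $\varphi_t(h)$ does not depend on $t$. When $M$ is compact, the case $N=W=C=M$ shows that $\Homeo(M)$ and $\Homeo_\partial(M)$ are locally contractible, as was first proved by \v{C}ernavski\u{\i}~\cite{Cernavskii}. We will mostly use the theorem in the following form.

\begin{lemma}\label{cutoff:lemma}
Let $W\subseteq N$ be open, let $C\subseteq W$ be compact, and let $S,D\subseteq N$ be disjoint closed sets. There exist a compact set $C'\subseteq W$, a neighbourhood $P$ of the identity in $\Homeo^S_\partial(N)$ and a continuous map $\kappa\colon P\to\Homeo_\partial^{C'}(N)$ such that:
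\begin{enumerate}
\item $\kappa(g)=g$ on $C$, and $\kappa(g)=\Id$ on $D$;
\item if $g$ is the identity on $W$, then $\kappa(g)=\Id$.
\end{enumerate}
\end{lemma}
\begin{pf}
Apply Theorem~\ref{EK:teo} with $D'=N\setminus S$, and let $P$ consist of those $g$ for which $g^{-1}|_W\in Q$. Let $k\colon N\to N$ be equal to $\varphi_1(g^{-1}|_W)$ on $W$ and to $g^{-1}$ outside $C'$. Since $k(W)=g^{-1}(W)$, this is a homeomorphism. It depends continuously on $g$, and it is the identity on $C\cup D\cup\partial N$. We may therefore set $\kappa(g)=g\circ k$.
\end{pf}

For a parameter space $Z$, we now define
$$
\calH_Z(N)=\bigcup_{S\subseteq N\ {\rm compact}}\Homeo_\partial^S(N)\langle Z\rangle .
$$
If $V\subseteq N$ is open, extension by the identity makes $\calH_Z(V)$ a subgroup of $\calH_Z(N)$.

\begin{lemma}\label{frag:lemma}
Let $V,V'\subseteq N$ be open. Then $\calH_Z(V)$ is normal in $\calH_Z(N)$, and
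$$
\calH_Z(V\cap V')=\calH_Z(V)\cap\calH_Z(V'),\qquad \calH_Z(V\cup V')=\calH_Z(V)\,\calH_Z(V').
$$
\end{lemma}
\begin{pf}
Let $f$ be supported in a compact set $S\subseteq V$, and let $S'\subseteq V$ be a compact neighbourhood of $S$. Any $g\in\calH_Z(N)$ tends to the identity, so eventually $g(z)(S)\subseteq S'$. Thus $gfg^{-1}$ is eventually supported in $S'$, and this proves normality. The first equality is clear.

Let now $f$ be supported in a compact set $S\subseteq V\cup V'$. Choose a compact neighbourhood $C\subseteq V$ of $S\setminus V'$. The closed set $N\setminus(\Int C\cup V')$ misses $S$, so it has a closed neighbourhood $D$ which misses $S$. By Lemma~\ref{cutoff:lemma} with $W=V$ we obtain an element $f_1=\kappa\circ f$ of $\calH_Z(V)$ that agrees with $f$ on $C\cup D$. Then $f_1^{-1}f$ is supported in $(S\cup C')\setminus(\Int C\cup\Int D)$, which is a compact subset of $V'$.
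\end{pf}

\section{Infinitesimal acyclicity of homeomorphism groups}\label{acyclic:sec}
Fix $m\geq 1$, and let $\R^m_+=\R^{m-1}\times[0,\infty)$. Theorem~\ref{acyclic:teo} will follow from its local version:

\begin{prop}\label{local:prop}
The group $\calH_Z(V)$ is acyclic for every open $V\subseteq\R^m_+$ and every parameter space $Z$.
\end{prop}

The proof occupies Subsections~\ref{scale:subsec}--\ref{rep:subsec}, and is by induction on the degree. We fix $n\geq1$ and assume that $\calH_Z(V)$ is $(n-1)$--acyclic for \emph{all} $V$ and \emph{all} $Z$, which is an empty assumption if $n=1$. We then fix $V$, $Z=(Z,Z_0,\calF)$ and a class $\alpha\in H_n(\calH_Z(V))$, and we show that $\alpha=0$.

\subsection{A change of scale}\label{scale:subsec}
If $g$ is a homeomorphism of $\R^m$ or of $\R^m_+$, we set $\|g\|=\sup_p|g(p)-p|$.

The class $\alpha$ comes from a subgroup $F$ generated by finitely many germs $f_1,\ldots,f_l$. We represent them by maps $U_0\to\Homeo_\partial^K(\R^m_+)$, where $U_0\in\calF$ and $K\subseteq V$ is compact. The function
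$$
\vare(z)=\max_i\|f_i(z)\|^{1/2}
$$
is continuous, vanishes on $U_0\cap Z_0$, and tends to $0$. After shrinking $U_0$ we have $\vare<1$. Let $Y$ be the open set $\{z\in U_0\,|\,\vare(z)>0\}$. A property of points of $Y$ will be said to hold eventually if it holds on $U\cap Y$ for some $U\in\calF$.

\begin{lemma}\label{scale:lemma}
There exist homeomorphisms $\theta_y\colon\R^m\to\Int\R^m_+$, depending continuously on $y\in Y$, with the following properties:
\begin{enumerate}
\item $\|\theta_y^{-1}f_i(y)\,\theta_y\|\leq c\,\vare(y)$, where the constant $c$ only depends on $K$;
\item $|\theta_y(\xi)-\theta_y(\xi')|\leq(2+|\theta_y(\xi)|)\,|\xi-\xi'|\,\vare(y)$ for all $\xi,\xi'\in\R^m$;
\item if $y_0\in Y$, $p_0\in\partial\R^m_+$ and $R>0$, then
$$
\sup\big\{|\theta_y(\xi')-p_0|\ \big|\ |\xi'-\theta_y^{-1}(p)|\leq R\big\}\longrightarrow 0
$$
as $(y,p)\in Y\times\Int\R^m_+$ tends to $(y_0,p_0)$.
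\end{enumerate}
\end{lemma}

The proof is given in Appendix~\ref{scale:app}. It is only needed because of the boundary: for closed manifolds one may replace $\R^m_+$ by $\R^m$ throughout, and take $\theta_y(\xi)=\vare(y)\,\xi$.

Since $\vare$ tends to $0$, property~(2) has the following consequence.
\begin{itemize}
\item[$(\ast)$] If $L\subseteq V$ is compact, $L'\subseteq V$ is a compact neighbourhood of $L$ and $R>0$, then the $R$--neighbourhood of $\theta_y^{-1}(L)$ is eventually contained in $\theta_y^{-1}(L')$.
\end{itemize}

Let $E$ be the group of germs of continuous maps $g\colon U\cap Y\to\Homeo(\R^m)$, $U\in\calF$, for which there are a constant $R$ and a compact set $L\subseteq V$ such that eventually
\begin{equation}\label{E:eq}
\|g(y)\|\leq R\qquad\text{and}\qquad g(y)\ \text{is supported in}\ \theta_y^{-1}(L).
\end{equation}
Let $\Lambda\subseteq E$ be the subgroup defined by the condition that $\|g(y)\|$ tends to $0$.

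\begin{lemma}\label{factor:lemma}
The inclusion of $F$ in $\calH_Z(V)$ factors through the inclusion $\Lambda\to E$.
\end{lemma}
\begin{pf}
Take $g\in E$, and choose $U\in\calF$, $U\subseteq U_0$, such that $g$ is defined and satisfies~\eqref{E:eq} on $U\cap Y$. For $(z,p)\in U\times\R^m_+$ we set
$$
\Theta(g)(z)(p)=\left\{\begin{array}{ll}\theta_z\, g(z)\,\theta_z^{-1}(p)\quad&\text{if }z\in Y\text{ and }p\in\Int\R^m_+,\\ p&\text{otherwise.}\end{array}\right.
$$
Each $\Theta(g)(z)$ is a bijection supported in $L$. By Lemma~\ref{scale:lemma}--(2), it moves points by at most $c'\vare(z)$, where $c'$ only depends on $R$ and $L$.

The map $(z,p)\mapsto\Theta(g)(z)(p)$ is continuous. This is clear when $z\in Y$ and $p\in\Int\R^m_+$, it follows from Lemma~\ref{scale:lemma}--(3) when $z\in Y$ and $p\in\partial\R^m_+$, and it follows from the estimate just made when $\vare(z)=0$. The same applies to $g^{-1}$. Hence $\Theta(g)$ is a continuous map $U\to\Homeo^L_\partial(\R^m_+)$, which is trivial on $U\cap Z_0$ and tends to the identity. We have thus defined a homomorphism $\Theta\colon E\to\calH_Z(V)$.

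By Lemma~\ref{scale:lemma}--(1), sending $f$ to the germ of $y\mapsto\theta_y^{-1}f(y)\,\theta_y$ defines a homomorphism $F\to\Lambda$. Its composition with $\Theta$ is the inclusion of $F$, because every $f_i$ is trivial on $U_0\setminus Y$.
\end{pf}

It is therefore enough to prove that $H_n(\Lambda)\to H_n(E)$ is zero.

\subsection{Periodic supports}
Let $\pi\colon\R^m\to T=\R^m/\Z^m$ be the projection. For an open set $O\subseteq T$, let $\Lambda(O)$ consist of the elements of $\Lambda$ that are eventually supported in $\pi^{-1}(S)$ for some compact $S\subseteq O$. Then $\Lambda(T)=\Lambda$ and $\Lambda(O\cap O')=\Lambda(O)\cap\Lambda(O')$. Since the elements of $\Lambda$ tend uniformly to the identity, the argument of Lemma~\ref{frag:lemma} shows that $\Lambda(O)$ is normal in $\Lambda$.

We choose open balls $B_1,\ldots,B_r\subseteq\R^m$ of radius $1/8$ such that the sets $O_j=\pi(B_j)$ cover $T$. For every compact $L\subseteq V$, we consider the parameter space
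$$
Z_L=\Big(Y\times\Z^m,\ \{(y,v)\,|\,\theta_y(v)\notin L\},\ \{(U\cap Y)\times\Z^m\,|\,U\in\calF\}\Big).
$$
Note that convergence in $Z_L$ is uniform in $v\in\Z^m$, and that the groups $\calH_{Z_L}(W)$ increase with $L$. For $g\in\Lambda$ and $v\in\Z^m$ we write $g^v(y)(\xi)=g(y)(\xi+v)-v$.

\begin{lemma}\label{cells:lemma}
Let $O\subseteq O_j$ be open, and set $W=B_j\cap\pi^{-1}(O)$. The formula $h(y,v)=g^v(y)|_W$ defines an isomorphism
$$
\Lambda(O)\cong\bigcup_{L\subseteq V\ {\rm compact}}\calH_{Z_L}(W),\qquad g\mapsto h .
$$
In particular, $\Lambda(O)$ is $(n-1)$--acyclic.
\end{lemma}
\begin{pf}
Let $g\in\Lambda(O)$. Eventually $g(y)$ is supported both in $\theta_y^{-1}(L)$ and in $S+\Z^m$, for some compact sets $L\subseteq V$ and $S\subseteq W$. Distinct integral translates of $W$ are at distance at least $3/4$, so eventually $g(y)$ preserves each of them. Thus $h$ is a germ of a continuous map with values in $\Homeo_\partial^S(W)$, and it tends to the identity because $\sup_v\|h(y,v)\|=\|g(y)\|$. If $h(y,v)\neq\Id$, then $v+W$ meets $\theta_y^{-1}(L)$. By~$(\ast)$ this eventually forces $\theta_y(v)\in L'$, where $L'\subseteq V$ is a compact neighbourhood of $L$. So $h\in\calH_{Z_{L'}}(W)$.

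Conversely, given $h\in\calH_{Z_L}(W)$, let $g(y)$ act on each $v+W$ as the translate of $h(y,v)$, and trivially elsewhere. Then $g(y)$ depends continuously on $y$, and $\|g(y)\|$ tends to $0$. Moreover, $g(y)$ is supported within bounded distance of $\theta_y^{-1}(L)$, so $g\in\Lambda(O)$ by~$(\ast)$. The two constructions are mutually inverse homomorphisms.

Finally, a translate of $W$ is an open subset of $\R^m_+$, so each $\calH_{Z_L}(W)$ is $(n-1)$--acyclic by the inductive hypothesis. Homology commutes with directed unions, and the last assertion follows.
\end{pf}

\begin{lemma}\label{periodic:lemma}
We have $\Lambda(O_j\cup O')=\Lambda(O_j)\,\Lambda(O')$ for every open $O'\subseteq T$.
\end{lemma}
\begin{pf}
Let $g\in\Lambda$ be supported in $\theta_y^{-1}(L)$ and in $\pi^{-1}(S)$, where $L\subseteq V$ and $S\subseteq O_j\cup O'$ are compact. Choose a compact neighbourhood $C\subseteq O_j$ of $S\setminus O'$, and a closed neighbourhood $D$ of $T\setminus(\Int C\cup O')$ which misses $S$. We apply Lemma~\ref{cutoff:lemma} in $\R^m$ to the open set $B_j$, the compact set $B_j\cap\pi^{-1}(C)$, and the closed sets $\pi^{-1}(S)$ and $\pi^{-1}(D)$.

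All the homeomorphisms $g^v(y)$ are supported in $\pi^{-1}(S)$, and $\|g^v(y)\|=\|g(y)\|$. So eventually $g^v(y)\in P$ for every $v$, and $h(y,v)=\kappa(g^v(y))$ tends to the identity uniformly in $v$. By Lemma~\ref{cutoff:lemma}--(2) we have $h(y,v)=\Id$ unless $v+B_j$ meets $\theta_y^{-1}(L)$. Hence $h\in\calH_{Z_{L'}}(B_j)$, with $L'$ as in~$(\ast)$.

Let $g_1\in\Lambda(O_j)$ correspond to $h$ under Lemma~\ref{cells:lemma}. By Lemma~\ref{cutoff:lemma}--(1), the germs $g_1$ and $g$ agree on $\pi^{-1}(C\cup D)$. Since $T\setminus(\Int C\cup\Int D)$ is a compact subset of $O'$, we get $g_1^{-1}g\in\Lambda(O')$.
\end{pf}

All the hypotheses of Lemma~\ref{cover:lemma} are now verified, so $H_n(\Lambda)$ is generated by the images of the groups $H_n(\Lambda(O_j))$.

\subsection{Infinite repetition}\label{rep:subsec}
The next lemma thus shows that $\alpha=0$, and completes the proof of Proposition~\ref{local:prop}.

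\begin{lemma}
For every $j$, the map $H_n(\Lambda(O_j))\to H_n(E)$ is zero.
\end{lemma}
\begin{pf}
Write $B=B_j$, and let $B'$ and $B^+$ be the concentric open balls of radii $1/6$ and $1/4$. Let $\tau_s$ be a flow with compact support in $B^+$ which, for $s\geq0$, acts on $B'$ by contracting homotheties centred at a point of $B'\setminus\overline B$. If the contraction is fast enough and $\tau=\tau_1$, then the balls $\tau^k(\overline B)$, $k\geq0$, are pairwise disjoint and converge to a point. For a homeomorphism $h$ supported in $\overline B$, the infinite product
$$
\phi(h)=\prod_{k\geq1}\tau^kh\,\tau^{-k}
$$
is then a homeomorphism supported in $B^+$. The map $\phi$ is a continuous homomorphism, its image commutes with all the homeomorphisms supported in $\overline B$, and
\begin{equation}\label{swindle:eq}
\tau^{-1}\phi(h)\,\tau=h\,\phi(h).
\end{equation}

Let $g\in\Lambda(O_j)$ correspond to $h\in\calH_{Z_L}(B)$. We let $\Phi(g)(y)$ act on each ball $v+B^+$ as the translate of $\phi(h(y,v))$, and trivially elsewhere. This homeomorphism depends continuously on $y$, moves points by at most $1/2$, and is supported within bounded distance of $\theta_y^{-1}(L)$. By~$(\ast)$ we obtain a homomorphism $\Phi\colon\Lambda(O_j)\to E$, whose image commutes with $\Lambda(O_j)$.

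A finitely generated subgroup of $\Lambda(O_j)$ lies in $\calH_{Z_L}(B)$ for a single $L$. Choose a continuous function $\chi\colon\R^m_+\to[0,1]$ which has compact support in $V$ and equals $1$ on $L$. Let $\sigma(y)$ act on $v+B^+$ as the translate of $\tau_s$, where $s=\chi(\theta_y(v))$, and trivially elsewhere. Again by~$(\ast)$ we have $\sigma\in E$. For every $g$ in our subgroup,
$$
\sigma^{-1}\Phi(g)\,\sigma=g\,\Phi(g).
$$
Indeed, if $\theta_y(v)\in L$, then on $v+B^+$ this is equation~\eqref{swindle:eq}. Otherwise $h(y,v)=\Id$, and both sides are the identity on $v+B^+$. Since $\Lambda(O_j)$ is $(n-1)$--acyclic, Lemma~\ref{mather:lemma} applies.
\end{pf}

\subsection{Proof of Theorem~\ref{acyclic:teo}}
If $\dim M=0$ the groups are discrete, and all the groups of germs are trivial. Otherwise, cover $M$ by finitely many open sets $V_j$ homeomorphic to open subsets of $\R^m_+$. By Proposition~\ref{local:prop}, the group $\calH_Z(V)$ is acyclic whenever $V$ is open in some $V_j$. Lemmas~\ref{frag:lemma} and~\ref{cover:lemma} then show that $\calH_Z(M)=\Homeo_\partial(M)\langle Z\rangle$ is acyclic.

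If $\partial M\neq\emptyset$, choose a collar $\partial M\times[0,1]\subseteq M$~\cite{Brown}, and let $\varphi_t$ be given by Theorem~\ref{EK:teo} for $N=W=C=\partial M$. Any $g\in\Homeo(\partial M)$ close to the identity extends to $M$ by the formula $(x,t)\mapsto(\varphi_t(g)(x),t)$ on the collar, and by the identity elsewhere. The extension depends continuously on $g$, and is trivial if $g$ is. Therefore the sequence
$$
1\longrightarrow\Homeo_\partial(M)\langle Z\rangle\longrightarrow\Homeo(M)\langle Z\rangle\longrightarrow\Homeo(\partial M)\langle Z\rangle\longrightarrow1
$$
is exact. The two outer groups are acyclic by the previous paragraph, and by~\eqref{lhs:eq} so is the middle one. \qed

\section{Cohomology of infinitesimally acyclic groups}\label{comparison:sec}
In this section we prove Theorem~\ref{comparison:teo}. We treat four classes of real functions at once: arbitrary, continuous, bounded, and bounded continuous. A subscript $\bullet$ stands for any of these classes, so that $C^p_\bullet(G)$ is the space of the functions of class $\bullet$ on $G^p$.

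\subsection{Alexander--Spanier cochains}
Let $X$ be a metrizable space. A function on $X^{q+1}$ is \emph{locally zero} if it vanishes near the diagonal, or equivalently if it vanishes on $U^{q+1}$ for every $U$ in some open cover of $X$. Let $A^q_\bullet(X)$ be the space of the functions of class $\bullet$ on $X^{q+1}$, modulo the locally zero ones. By Urysohn's Lemma, this is also the space of germs along the diagonal of functions of class $\bullet$ defined near the diagonal. The usual differential
$$
\delta\varphi(y_0,\ldots,y_{q+1})=\sum_{j=0}^{q+1}(-1)^j\varphi(y_0,\ldots,y_{j-1},y_{j+1},\ldots,y_{q+1})
$$
makes $A_\bullet^\ast(X)$ a complex, which is natural with respect to continuous maps.

The unbounded case of the next statement is classical. The smoothing operator in the proof is given by the partition of unity formula that Frigerio~\cite[Section 4]{Frigerio} uses to produce bounded continuous singular cochains.

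\begin{prop}\label{columns:prop}
The inclusions $A_c^\ast(X)\to A^\ast(X)$ and $A^\ast_{b,c}(X)\to A_b^\ast(X)$ induce isomorphisms in cohomology.
\end{prop}
\begin{pf}
We show that the quotient complexes are exact. Let $\varphi$ be a (bounded) function on $X^{q+1}$ such that $\delta\varphi=\psi+\zeta$, where $\psi$ is (bounded and) continuous, and $\zeta$ vanishes on $U^{q+2}$ for every $U$ in an open cover $\mathcal U$. Since $X$ is paracompact, $\mathcal U$ has an open star refinement $\mathcal V$: for every $V\in\mathcal V$, the members of $\mathcal V$ that meet $V$ all lie in a single member of $\mathcal U$. Take a locally finite partition of unity $\{\lambda_i\}$, with $\lambda_i$ supported in $V_i\in\mathcal V$, and points $x_i\in V_i$.

For $y\in X$, let $\overline y$ be the formal convex combination $\sum_i\lambda_i(y)\,x_i$. We extend functions multilinearly to such combinations, and for any function $\beta$ on $X^{k+1}$ we set
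\begin{align*}
\mathsf S\beta(y_0,\ldots,y_k)&=\beta(\overline y_0,\ldots,\overline y_k),\\
\mathsf T\beta(y_0,\ldots,y_{k-1})&=\sum_{j=0}^{k-1}(-1)^j\beta(y_0,\ldots,y_j,\overline y_j,\ldots,\overline y_{k-1}),
\end{align*}
with $\mathsf T\beta=0$ if $k=0$. Since $\sum_i\lambda_i=1$, the prism identity $\delta\mathsf T+\mathsf T\delta=\mathsf S-\Id$ holds. Hence
$$
\varphi+\delta\mathsf T\varphi=\mathsf S\varphi-\mathsf T\psi-\mathsf T\zeta .
$$
Both operators preserve boundedness. By local finiteness, $\mathsf S\varphi$ and $\mathsf T\psi$ are continuous. If $y_0,\ldots,y_q$ lie in one $V\in\mathcal V$, then all the points that occur in $\mathsf T\zeta(y_0,\ldots,y_q)$ lie in one member of $\mathcal U$, so $\mathsf T\zeta$ is locally zero. Thus $\varphi$ is a coboundary in the quotient complex.
\end{pf}

\subsection{A double complex}
Let $G$ be a metrizable group. The spaces
$$
A_\bullet^{p,q}=A_\bullet^q(G^p),\qquad p,q\geq0,
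$$
form a first quadrant double complex. The vertical differential is $\delta$, and the horizontal one is induced by the face maps of the bar construction. The row $q=0$ is $C^\ast_\bullet(G)$, so discarding the other rows gives a chain map
$$
{\rm pr}\colon\Tot A_\bullet\longrightarrow C^\ast_\bullet(G).
$$

\begin{prop}\label{rows:prop}
If $G$ is infinitesimally acyclic, then ${\rm pr}$ induces an isomorphism in cohomology, for each of the four classes of functions.
\end{prop}
\begin{pf}
Fix $q$. Let $\Pi=G^{q+1}$, let $\Delta\cong G$ be the diagonal subgroup, and let $r\colon\Pi\to\Delta$ be the homomorphism $r(g_0,\ldots,g_q)=(g_0,\ldots,g_0)$. Reordering the coordinates identifies $(G^p)^{q+1}$ with $\Pi^p$, and its diagonal with $\Delta^p$. So $A_\bullet^{p,q}$ is the space of germs along $\Delta^p$ of functions of class $\bullet$ on $\Pi^p$, and the horizontal differential is the bar differential of $\Pi$. Restriction to $\Delta^p$ gives a chain map
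$$
\res\colon A_\bullet^{\ast,q}\longrightarrow C^\ast_\bullet(G),
$$
and the pull-back $r^\ast$ is a right inverse of $\res$. We claim that $r^\ast\circ\res$ is chain homotopic to the identity.

Let $\Gamma_p$ be the group of germs along $\Delta^p$ of continuous maps of pairs $(\Pi^p,\Delta^p)\to(\Pi,\Delta)$. Composition with $r$ retracts $\Gamma_p$ onto the subgroup $\Gamma'_p$ of the germs with values in $\Delta$. The kernel consists of the germs $(1,\gamma_1,\ldots,\gamma_q)$ in which every $\gamma_i$ is trivial on $\Delta^p$. In other words it is $G\langle Z\rangle^q$, where $Z$ is given by $\Pi^p$, by $\Delta^p$ and by the open neighbourhoods of $\Delta^p$. This kernel is acyclic, so the retraction $\Gamma_p\to\Gamma_p'$ is a homology isomorphism. Denoting by $C_\ast$ the integral bar complex, we deduce that
\begin{equation}\label{kernel:eq}
\ker\big(C_\ast(\Gamma_p)\to C_\ast(\Gamma'_p)\big)\quad\text{is an exact complex.}
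\end{equation}

A $k$--tuple of elements of $\Gamma_p$ is a germ of a map $(\Pi^p,\Delta^p)\to(\Pi^k,\Delta^k)$, and $C_k(\Gamma_p)$ is the free abelian group on these germs. Composition of germs extends to an associative bilinear product $C_l(\Gamma_k)\times C_k(\Gamma_p)\to C_l(\Gamma_p)$. Let $1_k,r_k\in C_k(\Gamma_k)$ be the germs of the identity and of $r\times\ldots\times r$, and let $\partial_k\in C_{k-1}(\Gamma_k)$ be the alternating sum of the face maps. On $C_k(\Gamma_p)$, the boundary operator is left multiplication by $\partial_k$, and the map in~\eqref{kernel:eq} is left multiplication by $r_k$. We have
$$
\partial_{k-1}\partial_k=0,\qquad r_kr_k=r_k,\qquad\partial_kr_k=r_{k-1}\partial_k .
$$

We construct inductively chains $h_p\in C_{p+1}(\Gamma_p)$ such that
\begin{equation}\label{homotopy:eq}
\partial_{p+1}h_p+h_{p-1}\partial_p=1_p-r_p,\qquad r_{p+1}h_p=0 .
\end{equation}
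As $1_0=r_0$, we may start with $h_{-1}=h_0=0$. For $p\geq1$, set $z=1_p-r_p-h_{p-1}\partial_p$. The relations above and~\eqref{homotopy:eq} for $p-1$ give $\partial_pz=0$ and $r_pz=0$. By~\eqref{kernel:eq} there exists $h_p$ with $\partial_{p+1}h_p=z$ and $r_{p+1}h_p=0$, as required.

Each $h_p$ is a \emph{finite} linear combination of germs of continuous maps of pairs. Pulling back along it therefore defines an operator $A_\bullet^{p+1,q}\to A_\bullet^{p,q}$ for each of the four classes, and~\eqref{homotopy:eq} proves the claim.

We now let $q$ vary. The maps $\res$ form a morphism from $A_\bullet$ to the double complex $A'_\bullet$ whose rows are all equal to $C^\ast_\bullet(G)$, and whose vertical differential out of the row $q$ is zero for even $q$ and the identity for odd $q$. By the claim, this morphism induces an isomorphism on the cohomology of each row, hence on that of the total complexes. The projection of $\Tot A'_\bullet$ onto the row $q=0$ also induces an isomorphism, because its kernel has exact columns. The composition of these two maps is ${\rm pr}$.
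\end{pf}

\subsection{Proof of Theorem~\ref{comparison:teo}}
By Proposition~\ref{columns:prop} for $X=G^p$, the inclusions $A_c\to A$ and $A_{b,c}\to A_b$ induce isomorphisms on the cohomology of each column, hence on that of the total complexes. They commute with ${\rm pr}$, so Proposition~\ref{rows:prop} shows that $i^\ast$ and $i_b^\ast$ are isomorphisms.

Suppose now that $G$ is locally contractible. For a space $X$, let $S^\ast(X)$ be the complex of real singular cochains, and let $\overline S{}^\ast(X)$ be its quotient by the cochains that vanish on all the simplices subordinate to some open cover. Evaluation on the vertices of a simplex and the quotient map give natural chain maps
$$
A^\ast(X)\longrightarrow\overline S{}^\ast(X)\longleftarrow S^\ast(X).
$$
Both are the identity in degree zero. If $X$ is metrizable and locally contractible, then both induce isomorphisms in cohomology~\cite[Sections 6.5 and 6.9]{Spanier}. This applies to $X=G^p$. By Proposition~\ref{rows:prop}, the projection of the total complex of $S^q(G^p)$ onto its row $S^0(G^\ast)=C^\ast(G^\delta)$ therefore induces an isomorphism in cohomology. This total complex computes $H^\ast(BG;\R)$, naturally in $G$~\cite[Proposition 5.15]{Dupont}. Naturality for the homomorphism $G^\delta\to G$ shows that the projection induces $\eta^\ast$. \qed

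\section{Proofs of Theorems~\ref{main:teo}, \ref{bounded:teo} and Corollary~\ref{ex:cor}}\label{final:sec}
Let $G$ be an open subgroup of $\Homeo(M)$ or of $\Homeo_\partial(M)$, where $M$ is compact. Then $G$ is metrizable, and it is locally contractible by Theorem~\ref{EK:teo}. Passing to an open subgroup does not change the groups of germs, so $G$ is infinitesimally acyclic by Theorem~\ref{acyclic:teo}. Theorems~\ref{main:teo} and~\ref{bounded:teo} now follow from Theorem~\ref{comparison:teo}.

For the corollary we only need the weak homotopy types of the groups involved. The inclusions ${\rm SO}(2)\to\Homeo_+(S^1)$ and ${\rm SO}(3)\to\Homeo_+(S^2)$ are weak equivalences~\cite{Kneser}, and so is the projection $\Homeo_+(\Sigma)\to{\rm Mod}(\Sigma)$~\cite{Hamstrom}. The group $\Homeo_\partial(D^m)$ is contractible by the Alexander trick. \qed

\begin{rem}
By Theorem~\ref{bounded:teo}, every bounded cocycle on $G$ is the sum of a bounded continuous cocycle and of the coboundary of a bounded cochain. By the Open Mapping Theorem, the first summand can be chosen with norm at most a constant times the norm of the given cocycle, the constant depending only on $G$ and on the degree. So $i_b^\ast$ is bi-Lipschitz in each degree for the seminorms induced by the supremum norm. Our argument does not show that it is isometric.
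\end{rem}

\appendix
\section{Rescaling the half--space}\label{scale:app}
We prove here Lemma~\ref{scale:lemma}. Points of $\R^m_+$ are written as $(x,t)$, with $x\in\R^{m-1}$ and $t\geq0$.

\subsection{An auxiliary function}
For $y\in Y$ and $t\geq0$, let $\omega_y(t)$ be the largest displacement of a point of $\R^{m-1}\times[0,t]$ under the homeomorphisms $f_i(y)^{\pm1}$. These are supported in the compact set $K$ and fix the boundary. Hence $\omega$ is continuous in $(y,t)$ and non-decreasing in $t$, with $\omega_y(0)=0$ and $\omega_y(t)\leq\vare(y)^2<1$. We set $\psi_y(t)=2t+\omega_y(t)$ and, for $t>0$,
$$
b_y(t)=\sum_{k\geq0}\max\{0,\,1-\psi_y^k(t)\},
$$
where $\psi_y^k$ is the $k$--th iterate of $\psi_y$.

Since $\psi_y^k(t)\geq2^kt$, the $k$--th summand vanishes unless $t<2^{-k}$. So the sum is locally finite, and $b$ is continuous on $Y\times(0,\infty)$, non-increasing in $t$, and satisfies
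\begin{equation}\label{b1:eq}
t\,b_y(t)\leq2 .
\end{equation}
Every summand is continuous on $Y\times[0,\infty)$ and equals $1$ at $t=0$. Thus, for every $y_0\in Y$,
\begin{equation}\label{b2:eq}
b_y(t)\to\infty\qquad\text{as}\quad(y,t)\to(y_0,0).
\end{equation}
Shifting the index of summation gives
\begin{equation}\label{b3:eq}
0\leq b_y(t)-b_y(\psi_y(t))\leq1 .
\end{equation}
Together with~\eqref{b1:eq} and $\omega_y\leq\psi_y$, this implies
\begin{equation}\label{b4:eq}
b_y(t)\,\omega_y(t)\leq\omega_y(t)+b_y(\psi_y(t))\,\psi_y(t)\leq3 .
\end{equation}

\subsection{Proof of Lemma~\ref{scale:lemma}}
Write $\vare=\vare(y)$, and set
$$
w_y(t)=\frac1\vare+\vare\,b_y(t),\qquad u_y(t)=\frac t\vare-\vare\,b_y(t).
$$
By~\eqref{b2:eq}, the function $u_y$ is an increasing homeomorphism of $(0,\infty)$ onto $\R$. So $(x,t)\mapsto(w_y(t)\,x,\,u_y(t))$ is a homeomorphism $\Int\R^m_+\to\R^m$ that depends continuously on $y$. We let $\theta_y$ be its inverse, which also depends continuously on $y$. Given two points $(x,t)$ and $(x',t')$, we denote by $w,u$ and $w',u'$ the corresponding values of $w_y,u_y$.

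To prove~(1), let $(x',t')=f_i(y)(x,t)$. We may assume that the two points are distinct, so that both lie in $K$. We have $t'\leq\psi_y(t)$ and $t\leq\psi_y(t')$, whence $|b_y(t)-b_y(t')|\leq1$ by~\eqref{b3:eq} and monotonicity. Since $|t-t'|\leq\vare^2$, it follows that $|u-u'|\leq2\vare$ and $|w-w'|\leq\vare$. Using~\eqref{b4:eq} we also get
$$
|w'x'-wx|\leq|w'-w|\,|x'|+w\,\omega_y(t)\leq(|x'|+4)\,\vare ,
$$
and (1) follows.

Let now $(x,t)=\theta_y(\xi)$ and $(x',t')=\theta_y(\xi')$ be arbitrary, and set $d=|\xi-\xi'|$. As $b_y$ is non-increasing,
$$
\frac{|t-t'|}{\vare}+|w-w'|=|u-u'|\leq d .
$$
Therefore $|t-t'|\leq\vare d$ and $|w-w'|\leq d$, and
\begin{equation}\label{x:eq}
w'\,|x'-x|\leq|w'x'-wx|+|w-w'|\,|x|\leq(1+|x|)\,d .
\end{equation}
Since $w'\geq1/\vare$, this proves~(2).

Finally, suppose that $d\leq R$, that $y\to y_0\in Y$ and that $(x,t)\to p_0\in\partial\R^m_+$. Then $\vare\to\vare(y_0)>0$, so $w\to\infty$ by~\eqref{b2:eq}, and $w'\geq w-R$ tends to infinity uniformly in $\xi'$. By~\eqref{x:eq} we get $|x'-x|\to0$. Moreover $b_y(t')=(w'-1/\vare)/\vare$ tends to infinity, so $t'\to0$ by~\eqref{b1:eq}. This proves~(3). \qed

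\end{document}
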